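\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hs}{\mathbb H}
\newcommand{\Ex}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\hx}{\hat x}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\def\Xint#1{\mathchoice
{\XXint\displaystyle\textstyle{#1}}{\XXint\textstyle\scriptstyle{#1}}%
{\XXint\scriptstyle\scriptscriptstyle{#1}}%
{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}
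\vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
\def\avg{\Xint-}

\begin{document}

\title[The critical dimension for $p$-harmonic mappings]{The critical dimension for $p$-harmonic mappings into spaces of non-positive curvature in the sense of Busemann}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complete metric space with non-positive curvature in the sense of Busemann or, more generally, with a conical bicombing. Every Banach space is allowed. We prove that minimizers of the Korevaar--Schoen $p$-energy from an $n$-dimensional Riemannian manifold into $X$ are locally H\"older continuous, with an exponent independent of $X$, provided that
\[
n<p+2+2\sqrt{2(p-1)}.
\]
This bound is sharp for every $p\in(1,\infty)$. In particular, harmonic mappings into Busemann spaces are continuous for $n\le 6$, whereas for $n\geq 7$ they can be discontinuous on a dense set. On Euclidean domains, their points of positive energy density have codimension at least seven. If the target is infinitesimally uniformly smooth, H\"older continuity holds in all dimensions, but Lipschitz continuity fails even for flat Finsler targets.
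\end{abstract}

\maketitle

\section{Introduction and main results}

Let $M$ be an $n$-dimensional Riemannian manifold, $X$ a complete metric space and $1<p<\infty$. A guiding principle in the theory of $p$-harmonic mappings $u\colon M\to X$ is that non-positive curvature of $X$ prevents singularities. For metric spaces there are two classical notions of non-positive curvature, that of Alexandrov and the weaker one of Busemann. In this paper we determine how far the principle is true for the second.

\subsection{Background}

The regularity of harmonic mappings into non-positively curved manifolds goes back to Eells and Sampson \cite{ES}. For general Riemannian targets, minimizers are regular only off a small closed set, by the work of Schoen and Uhlenbeck \cite{SU82} for $p=2$ and of Hardt and Lin \cite{HL} for all $p$. Guo and Xiang \cite{GX} proved that stationary $p$-harmonic mappings with bounded image in a Cartan--Hadamard manifold are everywhere $C^{1,\alpha}$, for all $n$ and $p$. They closed their paper by pointing to more general spaces, among them Finsler manifolds.

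The theory for singular targets was founded by Gromov and Schoen \cite{GS}, Korevaar and Schoen \cite{KS} and Jost \cite{J94,J97}. Its central regularity theorem \cite{KS} says that harmonic mappings into CAT(0) spaces are locally Lipschitz in every dimension. It has since been extended to singular domains and to small balls in CAT(1) spaces; see for instance \cite{ZZ,Ge}. All of these results use comparison with triangles in a surface of constant curvature. This excludes every normed space whose norm does not come from an inner product.

Busemann's condition asks only that the distance between any two geodesics be convex. It agrees with Alexandrov's condition on Riemannian manifolds. It also holds in strictly convex Banach spaces and in complete simply connected reversible Berwald manifolds of non-positive flag curvature; see \cite{IL}. It is the condition that makes the energy convex, and it is the natural setting for much of Jost's existence theory \cite{J94,J97}. The Dirichlet problem is now known to be solvable in still larger classes, which contain all proper spaces and all dual Banach spaces \cite{GW}.

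Much less is known about regularity. In the conformal case $p=n$, H\"older continuity follows from hole filling; see \cite{LW16,GX19} for results of this kind. For smooth Finsler targets, Tachikawa \cite{Ta} proved partial regularity when $p=2$ and $n\le4$. We are not aware of a theorem or a counterexample for harmonic mappings into general Busemann spaces in any dimension $n\geq3$. Two questions therefore arise.

\begin{description}
\item[Regularity Question (Busemann)] \emph{Is every minimizing $p$-harmonic mapping into a complete Busemann space continuous?}
\smallskip
\item[Regularity Question (Finsler)] \emph{If the target is moreover a smooth Finsler manifold, is such a mapping locally Lipschitz?}
\end{description}

We shall see that the answer to the first question depends on the dimension, and we find the exact threshold. The answer to the second is negative.

\subsection{Main results}

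Throughout, $n\geq2$, $1<p<\infty$ and $\Omega\subset M$ is a domain. We work with the following class of targets; see \cite{DL}.

\begin{definition}
A complete metric space $(X,d)$ is \emph{conical} if one can choose, for all $P,Q\in X$, a constant speed geodesic $\sigma(P,Q,\cdot)\colon[0,1]\to X$ from $P$ to $Q$ so that
\[
d\big(\sigma(P,Q,t),\sigma(P',Q',t)\big)\le(1-t)\,d(P,P')+t\,d(Q,Q').
\]
The map $\sigma$ is called a conical bicombing.
\end{definition}

Complete Busemann spaces, closed convex subsets of Banach spaces and injective metric spaces are conical. A convex subset of a strictly convex normed space is a Busemann space.

A mapping $u$ in the Korevaar--Schoen space $W^{1,p}_{\rm loc}(\Omega,X)$ has at almost every $x$ an approximate metric differential. This is a seminorm $F_u=F_u(x,\cdot)$ on $T_xM$. For a smooth mapping into a normed space, $F_u(\theta)=\|\partial_\theta u\|$. The $p$-energy is
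\[
E(u,U)=\int_U e_u,\qquad e_u(x)=\avg_{|\theta|=1}F_u(x,\theta)^p\,d\theta .
\]
We call $u$ \emph{minimizing $p$-harmonic} if $E(u,U)\le E(v,U)$ whenever $U\subset\subset\Omega$ is open and $v\in W^{1,p}_{\rm loc}(\Omega,X)$ agrees with $u$ outside $U$. Set
\[
n_p=p+2+2\sqrt{2(p-1)} .
\]
Note that $n_2=4+2\sqrt2$ lies between $6$ and $7$.

\begin{theorem}\label{thm:regular}
If $n<n_p$, there is $\alpha=\alpha(n,p)>0$ such that every minimizing $p$-harmonic mapping from $\Omega$ into a conical space is locally $C^{0,\alpha}$.
\end{theorem}

No compactness, smoothness or uniform convexity of $X$ is assumed. The proof constructs, for arbitrary boundary values on a sphere, an extension which beats the homogeneous one by a fixed factor. The extension takes barycenters over small spheres of varying radius. It gains energy because nearby small spheres in $\Sp^{n-1}$ are closer in transport distance than their centers, a familiar effect of positive Ricci curvature \cite{RS}. A weighted H\"older inequality shows that the gain for any boundary values is at least the gain in one explicit model. The number $n_p$ then comes from Hardy's inequality.

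Our second result shows that nothing is lost in this argument.

\begin{theorem}\label{thm:singular}
Let $n\geq n_p$. There are compact convex subsets $X_0,X_1$ of Banach spaces and minimizing $p$-harmonic mappings $u_i\colon\R^n\to X_i$ such that
\begin{enumerate}
\item[(i)] $u_0$ is non-constant and homogeneous of degree $0$;
\item[(ii)] $u_1$ is essentially discontinuous at each point of a dense set.
\end{enumerate}
On every ball, each $u_i$ is the only minimizer with its boundary values. If $n>n_p$, the norms can be taken strictly convex, so that $X_0$ and $X_1$ are Busemann spaces.
\end{theorem}

Thus \emph{all minimizing harmonic mappings from $n$-dimensional domains into complete Busemann spaces are continuous if and only if $n\le6$}. The same threshold is known for harmonic mappings into a closed hemisphere \cite{JK,SU84,GSo}, where it is caused by positive curvature and is also governed by Hardy's inequality. Our $u_0$ is $x/|x|$ followed by the embedding of the sphere by its distance functions, an embedding familiar from filling problems \cite{BI}. We prove its minimality by a calibration.

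By (ii), there is no open regular set in general. The set at which energy concentrates is nevertheless small. As in \cite{GX}, put
\[
S_u=\Big\{a\in\Omega:\ \limsup_{r\to0}r^{p-n}E(u,B_r(a))>0\Big\}.
\]

\begin{theorem}\label{thm:dimension}
Let $n\geq n_p$ and $\Omega\subset\R^n$. For every minimizing $p$-harmonic mapping $u$ from $\Omega$ into a conical space,
\[
\dim_{\mathcal H}S_u\le n-\lceil n_p\rceil ,
\]
and this bound is attained.
\end{theorem}

The discontinuities in Theorem \ref{thm:singular} are caused by corners of the norm. We call $X$ \emph{infinitesimally uniformly smooth} if there is a function $\varpi(t)=o(t)$, $t\to0$, with the following property: the metric differential $F$ of any Sobolev mapping from a Euclidean domain into $X$ satisfies, almost everywhere,
\[
F(a+b)+F(a-b)\le2+\varpi(t)\quad\text{whenever }F(a)=1,\ F(b)\le t .
\]
Examples are CAT(0) spaces, uniformly smooth Banach spaces, and Finsler manifolds whose tangent norms have a common modulus of smoothness.

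\begin{theorem}\label{thm:smooth}
\begin{enumerate}
\item[(i)] If $X$ is conical and infinitesimally uniformly smooth, then for every $n$ each minimizing $p$-harmonic mapping into $X$ is locally $C^{0,\alpha}$, where $\alpha=\alpha(n,p,\varpi)>0$.
\item[(ii)] Let $n$ be sufficiently large in terms of $p$; for $p=2$ it suffices that $n\geq13$. For every $\alpha>0$ there are a finite-dimensional normed space, whose squared norm is smooth with positive definite Hessian off the origin, and a minimizing $p$-harmonic mapping from $\R^n$ into it which is not locally $C^{0,\alpha}$. There is also a discontinuous minimizer into a finite-dimensional strictly convex normed space.
\end{enumerate}
\end{theorem}

Part (i) is a metric counterpart of the H\"older estimate in \cite{GX}. Like that estimate and its model in \cite{GS}, it rests on contraction towards a point and on Poincar\'e's inequality. The mappings in part (ii) are those used by \v Sver\'ak and Yan \cite{SY} for general convex integrands. Here the integrand is dictated by a norm on the target.

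We also obtain a sharp Liouville theorem.

\begin{corollary}
All bounded minimizing $p$-harmonic mappings from $\R^n$ into conical spaces are constant if and only if $n<n_p$.
\end{corollary}

\begin{proof}
If $n<n_p$, let $r\to\infty$ in estimate \eqref{eq:holder} below. Otherwise use Theorem \ref{thm:singular}.
\end{proof}

\subsection{Structure of the paper}

Theorems \ref{thm:regular}--\ref{thm:smooth} are proved, in this order, in Sections \ref{sec:regular}--\ref{sec:smooth}. Section \ref{sec:remarks} records what remains open.

We write $B_r=B_r(0)$, and $\avg$ denotes a mean value. The letters $c$ and $C$ denote positive constants which may change from line to line.

\section{Proof of Theorem \ref{thm:regular}}\label{sec:regular}

\subsection{Preliminaries}

We use the following standard facts on Sobolev mappings from Euclidean domains \cite{KS,LW17,HKST}.
\begin{itemize}
\item The energy is the limit as $h\to0$ of the integrals of
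\[
h^{-p}\avg d(u(x),u(x+h\theta))^p\,d\theta,
\]
and local boundedness of these integrals characterizes $W^{1,p}_{\rm loc}$. The energy is lower semicontinuous under $L^p$ convergence.
\item Mappings with the same trace on a sphere can be glued. The restrictions of $u$ to almost all concentric spheres, and to almost all parallel planes, are Sobolev mappings whose metric differentials are the restrictions of $F_u$.
\item A suitable representative of $u$ is absolutely continuous, with speed $F_u(\Gamma,\dot\Gamma)$, along all Lipschitz curves $\Gamma$ outside a family of $p$-modulus zero.
\end{itemize}

Let $\mathcal P_1(X)$ be the space of Radon probability measures on $X$ with finite first moment, equipped with the $1$-Wasserstein distance. Every conical space admits a $1$-Lipschitz map
\begin{equation}\label{eq:bary}
\bary\colon\mathcal P_1(X)\to X\qquad\text{with}\qquad\bary(\delta_P)=P .
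\end{equation}
The construction is due to Es-Sahib and Heinich \cite{EH} and Navas \cite{Na} for Busemann spaces; see \cite{Ba} for the general case. In a Banach space one simply takes the mean.

We need two elementary observations. First, if $F$ is a seminorm on $\R^n$ and $\pi$ is an orthogonal projection, then convexity and reflection in the range of $\pi$ give
\begin{equation}\label{eq:projection}
\avg F(\pi\theta)^p\,d\theta\le\avg F(\theta)^p\,d\theta .
\end{equation}

Second, let $m\geq3$ and write $\theta=(\theta_1,\theta')\in\Sp^{m-1}$. Under the probability measure proportional to $|\theta'|^pd\theta$, the slope $s=\theta_1/|\theta'|$ has density
\[
\rho_m(s)=c\,(1+s^2)^{-(m+p)/2}.
\]
We denote expectation with respect to $\rho_m$ by $\Ex_m$. Moments of order less than $m+p-1$ are finite, and
\begin{equation}\label{eq:student}
\big((1+s^2)\rho_m\big)'=-(m+p-2)\,s\rho_m,\qquad \Ex_ms^2=\frac1{m+p-3}.
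\end{equation}
Moreover, for $m\geq3$ and $m>p$,
\begin{equation}\label{eq:threshold}
m<n_p\quad\Longleftrightarrow\quad(m-p)^2<4(m+p-3).
\end{equation}
Indeed, the right-hand side means $|m-p-2|<2\sqrt{2(p-1)}$. The inequality $p+2-m<2\sqrt{2(p-1)}$ is automatic, because $p+2-m<2$ and $p+2-m\le p-1$.

\subsection{Averaging over small spheres}

With Section \ref{sec:dimension} in mind, we allow some extra variables. Let $3\le m\le n$ and write
\[
x=(r\hx,x'')\in\R^m\times\R^{n-m},\qquad\hx\in\Sp^{m-1}.
\]
Functions on the half-space $\Hs=\{(r,x''):r>0\}$ are regarded also as $O(m)$-invariant functions of $x$. For $\theta\in\R^n$, let $\theta'$ be the component of $\theta$ tangent at $x$ to the orbit $O_x=r\Sp^{m-1}\times\{x''\}$, and let $\kappa=\avg|\theta'|^pd\theta$.

Let $U\subset\R^n$ be the preimage of a relatively compact open subset of $\Hs$. For $u\in W^{1,p}(U,X)$ define
\begin{align*}
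\Lambda_u(r,x'')&=\text{the mean of $F_u^p$ over the unit tangent bundle of $O_x$},\\
N_u(x)&=\max\{F_u(x,\nu):\ |\nu|\le1,\ \nu\perp T_xO_x\}.
\end{align*}
By Minkowski's inequality,
\begin{equation}\label{eq:split}
\Big|E(u,U)^{1/p}-\Big(\kappa\int_U\Lambda_u\,dx\Big)^{1/p}\Big|\le\|N_u\|_{L^p(U)}.
\end{equation}

\begin{lemma}\label{lem:average}
Let $\eta\in C_0^\infty(\Hs)$ be supported in $U$. There are continuous functions $W_\ep$ on $\Hs$, supported in $\spt\eta$ and satisfying
\begin{equation}\label{eq:expansion}
\lim_{\ep\to0}\frac{W_\ep}{\ep^2}=\frac{p(m-2)}{2(m-1)}\Big(\frac{r^2|\nabla\eta|^2}{m+p-3}-\eta^2\Big)\quad\text{uniformly},
\end{equation}
with the following property. For every conical $X$, every $u\in W^{1,p}(U,X)$ and every $\ep>0$, there is $v\in W^{1,p}(U,X)$ such that $v=u$ outside $\spt\eta$ and
\begin{equation}\label{eq:average}
E(v,U)^{1/p}\le\Big(\kappa\int_U\Lambda_u(1+W_\ep)\,dx\Big)^{1/p}+\|N_u\|_{L^p(U)}.
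\end{equation}
\end{lemma}

\begin{proof}
Put $\beta=\ep\eta$. For a unit vector $\omega\in\R^m$ orthogonal to $\hx$, let
\[
Y(x,\omega)=\big(r(\cos\beta\,\hx+\sin\beta\,\omega),\,x''\big)\in O_x .
\]
The map $Y$ is $O(m)$-equivariant and preserves orbits. Hence it pushes the product of Lebesgue measure and the uniform probability in $\omega$ forward to Lebesgue measure. For almost every $x$ we may therefore define $v(x)$ as the barycenter of the distribution of $\omega\mapsto u(Y(x,\omega))$. Clearly $v=u$ where $\beta=0$.

Let $x$ move with velocity $\theta$, and transport $\omega$ in parallel along $\hx$, so that $\dot\omega=-r^{-1}(\theta'\cdot\omega)\hx$. This transport preserves the uniform distribution of $\omega$. The velocity $\dot Y$ has a component of length $|\theta-\theta'|$ normal to the orbit, and its tangential component is
\begin{equation}\label{eq:V}
V=\cos\beta\,\big(\theta'-(\theta'\cdot\omega)\omega\big)+\big(\theta'\cdot\omega+r\partial_\theta\beta\big)(\cos\beta\,\omega-\sin\beta\,\hx).
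\end{equation}
Set $G(x,\theta)=\avg F_u(Y,\dot Y)\,d\omega$. Fix $\theta$ and a small $h>0$. Since $Y$ preserves measure, the curve traced by $Y$ avoids any given family of modulus zero for almost all initial data $(x,\omega)$. Coupling the measures by parallel transport and using \eqref{eq:bary}, we obtain
\[
d\big(v(x),v(x+h\theta)\big)\le\int_0^hG(x+t\theta,\theta)\,dt
\]
for almost every $x$ at distance more than $h$ from $\partial U$. It follows that $v$ is a Sobolev mapping and $E(v,U)\le\int_U\avg G^p\,d\theta\,dx$.

For $|\theta|=1$ we have
\[
G\le G_0+\avg N_u(Y)\,d\omega,\qquad G_0=\avg F_u(Y,V)\,d\omega .
\]
The second term has $L^p$ norm at most $\|N_u\|_{L^p(U)}$. To the first we apply H\"older's inequality with weight $|V|$:
\[
G_0^p\le\Big(\avg|V|\,d\omega\Big)^{p-1}\avg F_u\Big(Y,\frac V{|V|}\Big)^p|V|\,d\omega .
\]
Now rotate $(x,\theta,\omega)$ simultaneously and average over $O(m)$. The length $|V|$ does not change, while $(Y,V/|V|)$ becomes uniformly distributed over the unit tangent bundle of $O_x$. The rotational mean of $G_0^p$ is thus at most $\Lambda_u\,(\avg|V|\,d\omega)^p$. This proves \eqref{eq:average} with
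\[
1+W_\ep=\frac1\kappa\avg\Big(\avg|V|\,d\omega\Big)^pd\theta .
\]

It remains to expand $W_\ep$. Define
\[
L(\beta,b)=\avg_{\Sp^{m-2}}\sqrt{\cos^2\beta\,(1-\omega_1^2)+(\omega_1+b)^2}\,d\omega .
\]
By \eqref{eq:V}, $\avg|V|\,d\omega=|\theta'|\,L(\beta,r\partial_\theta\beta/|\theta'|)$. This is a $1$-homogeneous function of the projection of $\theta$ to an $m$-dimensional space containing $T_xO_x$ and $\nabla\beta$. Therefore
\[
1+W_\ep=\Ex_m\,L\big(\ep\eta,\ \ep r|\nabla\eta|\,s\big)^p .
\]
The expression under the square root equals $1+2\omega_1b+b^2-(1-\omega_1^2)\sin^2\beta$. Since $\avg\omega_1=0$ and $\avg\omega_1^2=1/(m-1)$,
\[
L(\beta,b)=1+\frac{m-2}{2(m-1)}(b^2-\beta^2)+o(\beta^2+b^2).
\]
Also $|L^p-1|\le C(\beta^2+b^2+|b|^{\max\{p,2\}})$, and $\max\{p,2\}<m+p-1$. Dominated convergence and \eqref{eq:student} give \eqref{eq:expansion}.
\end{proof}

\begin{lemma}\label{lem:hardy}
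If $m\geq3$ and $p<m<n_p$, there are $\eta\in C_0^\infty(\Hs\cap\{r<1\})$ and $\ep>0$ such that
\[
\int_{\Hs}W_\ep\,r^{m-1-p}\,dr\,dx''<0 .
\]
\end{lemma}

\begin{proof}
Take non-zero $\chi_1\in C_0^\infty((-\infty,0))$ and $\chi_2\in C_0^\infty(\R^{n-m})$, and set
\[
\eta=r^{-(m-p)/2}\chi_1(\ell^{-1}\log r)\,\chi_2(\ell^{-1}x'').
\]
The last factor is omitted if $m=n$. As $\ell\to\infty$,
\[
\frac{\int r^2|\nabla\eta|^2\,r^{m-1-p}}{\int\eta^2\,r^{m-1-p}}\to\frac{(m-p)^2}4 ,
\]
which is less than $m+p-3$ by \eqref{eq:threshold}. Fix a large $\ell$ and apply \eqref{eq:expansion}.
\end{proof}

For $p<n$ and $\varphi\in W^{1,p}(\Sp^{n-1},X)$, write $\bar\varphi(x)=\varphi(x/|x|)$. The key estimate is the following.

\begin{lemma}\label{lem:extension}
Let $n\geq3$ and $p<n<n_p$. There is $\delta=\delta(n,p)\in(0,1)$ such that, for every conical $X$, each $\varphi\in W^{1,p}(\Sp^{n-1},X)$ is the trace of some $v\in W^{1,p}(B_1,X)$ with
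\begin{equation}\label{eq:extension}
E(v,B_1)\le(1-\delta)E(\bar\varphi,B_1).
\end{equation}
\end{lemma}

\begin{proof}
Take $m=n$ and $u=\bar\varphi$. Then $N_u=0$, and $\Lambda_u$ is a constant multiple of $r^{-p}$. With $\eta$ and $\ep$ from Lemma \ref{lem:hardy}, Lemma \ref{lem:average} yields
\[
E(v,B_1)\le\Big(1+(n-p)\int_0^1W_\ep\,r^{n-1-p}\,dr\Big)E(\bar\varphi,B_1).\qedhere
\]
\end{proof}

\subsection{Decay of the energy}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Call $u$ a $Q$-minimizer if it satisfies the minimizing inequality with a factor $Q$ on the right. Every seminorm satisfies $\max_{|\theta|=1}F^p\le C\avg F^p$. Hence, in coordinates which are orthonormal at a given point, the ratio of the Riemannian and Euclidean energy densities tends to $1$ at that point, uniformly over all mappings. For any $Q>1$, a minimizer is thus locally a $Q$-minimizer of the Euclidean energy.

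A $Q$-minimizer on a domain in $\R^n$ remains one when regarded as a function of additional variables on which it does not depend. To see this, apply \eqref{eq:projection} to a competitor and compare on almost every slice parallel to $\R^n$. Since $n_p>p+2$, we may replace $n$ by $\max\{n,3,\lfloor p\rfloor+1\}$. So we assume that $n\geq3$ and $p<n<n_p$, and we choose $Q$ with $Q(1-\delta)=1-\delta/2$.

Write $E(r)=E(u,B_r(a))$. For almost every $r$, we apply Lemma \ref{lem:extension} to the restriction of $u$ to $\partial B_r(a)$. By \eqref{eq:projection},
\begin{equation}\label{eq:decay}
E(r)\le\frac{Q(1-\delta)}{n-p}\,r\int_{\partial B_r(a)}\avg F_u(\theta')^p\,d\theta\le\frac{1-\delta/2}{n-p}\,rE'(r).
\end{equation}
Define $\alpha>0$ by $n-p+p\alpha=(n-p)/(1-\delta/2)$, decreasing $\delta$ beforehand if necessary so that $\alpha<1$. Then $r^{p-n-p\alpha}E(r)$ is non-decreasing. Morrey's Dirichlet growth theorem \cite{Gi}, applied to the functions $d(u,P)$ with $P$ in a countable dense subset of the essential range, shows that $u$ is locally $C^{0,\alpha}$.

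Finally we record a scale-invariant estimate for minimizers on Euclidean balls. For $P\in X$ and a cut-off function $\zeta$, the competitor $v=\sigma(u,P,\zeta)$ satisfies $F_v\le(1-\zeta)F_u+|\nabla\zeta|\,d(u,P)$ on unit vectors. Thus, for $r_1<r_2$,
\[
E(r_1)\le C\big(E(r_2)-E(r_1)\big)+\frac C{(r_2-r_1)^p}\int_{B_{r_2}(a)}d(u,P)^p .
\]
Hole filling and the usual iteration \cite{Gi} give $E(r)\le Cr^{-p}\int_{B_{2r}(a)}d(u,P)^p$. Together with the decay above, this yields
\begin{equation}\label{eq:holder}
d(u(x),u(y))\le C(n,p)\Big(\frac{|x-y|}r\Big)^{\alpha}\Big(\avg_{B_{4r}}d(u,P)^p\Big)^{1/p},\qquad x,y\in B_r ,
\end{equation}
for every minimizer on $B_{4r}$.
\end{proof}

\section{Proof of Theorem \ref{thm:singular}}\label{sec:singular}

In this section $n\geq n_p$. In particular $n\geq4$ and $n>p$. We write $\Sp=\Sp^{n-1}$, $x=r\hx$, $\theta=\theta_1\hx+\theta'$, $\rho=\rho_n$ and $\Ex=\Ex_n$. Define
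\[
\phi\colon\Sp\to C(\Sp),\qquad\phi(y)(z)=\arcsin(y\cdot z).
\]
This is an isometric embedding for the geodesic distance on $\Sp$ and the supremum norm. Let $X_0$ be the closed convex hull of $\phi(\Sp)$. It is compact, and consists of the functions $\int\phi\,d\mu$, where $\mu$ is a probability measure on $\Sp$. Put $u_0(x)=\phi(\hx)$, so that $F_{u_0}(\theta)=|\theta'|/r$.

\subsection{A concavity lemma}

Given $\hx$, we write points of $\Sp$ as
\[
z=\sin\lambda\,\hx+\cos\lambda\,e,\qquad|\lambda|\le\pi/2,\quad|e|=1,\quad e\perp\hx .
\]
Then $dz=c\cos^{n-2}\lambda\,d\lambda\,de$. To $f\in X_0$ we associate the function $H\colon\R\to\R$ given by
\begin{equation}\label{eq:H}
H(\tan\lambda)=\avg\big(\phi(\hx)-f\big)(z)\,de .
\end{equation}

\begin{lemma}\label{lem:concave}
The function $H$ is odd, bounded and Lipschitz, and it is concave and non-decreasing on $[0,\infty)$. It vanishes identically only if $f=\phi(\hx)$.
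\end{lemma}

\begin{proof}
A random hyperplane separates two points of $\Sp$ with probability equal to their distance divided by $\pi$. This is the classical identity
\[
\arcsin(y\cdot z)=\frac\pi2\avg_{\Sp}\sgn(\xi\cdot y)\sgn(\xi\cdot z)\,d\xi .
\]
Write $\xi=\xi_1\hx+\xi'$ and $t=\tan\lambda$. Then
\[
\avg\sgn(\xi\cdot z)\,de=g\Big(\frac{t\xi_1}{|\xi'|}\Big),\qquad g(a)=\avg_{\Sp^{n-2}}\sgn(a+\omega_1)\,d\omega .
\]
The function $g$ is odd, with $g'(a)=c(1-a^2)^{(n-4)/2}$ for $|a|<1$ and $g'(a)=0$ for $|a|>1$. As $n\geq4$, it is Lipschitz, and concave and non-decreasing on $[0,\infty)$. For $f=\int\phi\,d\mu$ we obtain
\[
H(t)=\pi\int\avg_{\Sp}\mathbf 1_{\{(\xi\cdot\hx)(\xi\cdot y)<0\}}\;g\Big(\frac{t|\xi_1|}{|\xi'|}\Big)\,d\xi\,d\mu(y).
\]
Since $|\xi_1|/|\xi'|$ is integrable, $H$ inherits the properties of $g$. If $H\equiv0$, then $\mu=\delta_{\hx}$.
\end{proof}

\subsection{The calibration}

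Let $B$ be a ball, and let $v\in W^{1,p}(B,X_0)$ have the same trace as $u_0$. Denote by $H_x$ the function \eqref{eq:H} associated with $\hx$ and $f=v(x)$. Put
\[
\tau=\frac{n-p}2,\qquad q(s)=\frac{2\tau^2}{n+p-2}(1+s^2)-1-\tau^2s^2 .
\]

\begin{lemma}\label{lem:calibration}
There is $c=c(n,p)>0$ such that
\[
E(v,B)-E(u_0,B)\geq c\int_Br^{-p}\,\Ex\big[H_x'(\tau s)\,q(s)\big]\,dx .
\]
\end{lemma}

\begin{proof}
For $z\in\Sp$, let $v_z(x)=v(x)(z)$ and $w_z=v_z-\arcsin(\hx\cdot z)$. Then $w_z$ is a bounded function in $W_0^{1,p}(B)$. Evaluation at $z$ is $1$-Lipschitz, so for almost all $(x,z)$ we have $\partial_\theta v_z(x)\le F_v(x,\theta)$ for every $\theta$.

Write a unit vector as $\theta=|\theta'|(e+s\hx)$. We test the direction $\theta$ with the point
\[
z=\sin\lambda\,\hx+\cos\lambda\,e,\qquad\text{where}\quad\tan\lambda=\tau s .
\]
For fixed $x$, the map $\theta\mapsto z$ is a diffeomorphism of $\Sp$. For fixed $z$, the function $\lambda=\arcsin(\hx\cdot z)$ has gradient $e/r$, so that $\partial_\theta\lambda=|\theta'|/r=F_{u_0}(\theta)$. By convexity,
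\[
F_v(\theta)^p-F_{u_0}(\theta)^p\geq p\,r^{1-p}|\theta'|^p\,(e+s\hx)\cdot\nabla w_z .
\]
We integrate in $\theta$ and change variables to $z$. Define $\Psi$ by $\Psi(\lambda)\,d\lambda=\rho(s)\,ds$. Then
\begin{equation}\label{eq:calib}
E(v,B)-E(u_0,B)\geq c\int_{\Sp}\int_BZ_z\cdot\nabla w_z\,dx\,dz,
\end{equation}
where
\[
Z_z(x)=r^{1-p}\,\frac{\Psi(\lambda)}{\cos^{n-2}\lambda}\,(e+s\hx).
\]

Regard $z$ as the north pole. Then $\lambda$ is the latitude of $\hx$, $e$ is the unit vector pointing north, and $s=\tau^{-1}\tan\lambda$. The function $\Psi$ is $\cos^{n+p-2}\lambda$ times a smooth function. Hence $|Z_z|\le Cr^{1-p}$ and $|\nabla Z_z|\le Cr^{-p}\cos^{p-2}\lambda$, and $Z_z$ belongs to $L^{p/(p-1)}(B)\cap W^{1,1}(B)$. In polar coordinates,
\[
\dv Z_z=r^{-p}\,\frac{\Psi'+(n-p)s\Psi}{\cos^{n-2}\lambda}.
\]
We integrate by parts in \eqref{eq:calib} and then exchange the integrals. Since $\avg w_z(x)\,de=-H_x(\tan\lambda)$, the right-hand side becomes
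\[
c\int_Br^{-p}\int_{-\pi/2}^{\pi/2}(\Psi'+2\tau s\Psi)\,H_x(\tan\lambda)\,d\lambda\,dx .
\]
After an integration by parts in $\lambda$, the term with $\Psi'$ in the inner integral equals
\[
-\Ex\big[(1+\tau^2s^2)H_x'(\tau s)\big].
\]
By \eqref{eq:student}, the other term equals
\[
2\tau\,\Ex\big[sH_x(\tau s)\big]=\frac{2\tau^2}{n+p-2}\,\Ex\big[(1+s^2)H_x'(\tau s)\big].
\]
Adding the two proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
Since $n+p>4$, the function $q$ is strictly decreasing in $|s|$. By \eqref{eq:student} and \eqref{eq:threshold},
\[
\Ex q=\frac{(n-p)^2}{4(n+p-3)}-1\geq0 .
\]
By Lemma \ref{lem:concave}, $H_x'(\tau s)$ is non-negative and non-increasing in $|s|$. Two non-increasing functions of the same random variable have non-negative covariance, so
\begin{equation}\label{eq:chebyshev}
\Ex\big[H_x'(\tau s)q(s)\big]\geq\Ex\big[H_x'(\tau s)\big]\,\Ex q\geq0 .
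\end{equation}
The first inequality is strict unless $H_x'$ is constant. As $H_x$ is odd and bounded, this happens only if $H_x\equiv0$, that is, if $v(x)=u_0(x)$. Lemma \ref{lem:calibration} now shows that $u_0$ is the unique minimizer on $B$ with its boundary values. This proves (i).

Suppose next that $n>n_p$, so that $\Ex q>0$. Since $\Ex[H_x'(\tau s)]\geq cH_x(1)$, Lemma \ref{lem:calibration} and \eqref{eq:chebyshev} give
\begin{equation}\label{eq:strict}
E(v,B)-E(u_0,B)\geq c\int_Br^{-p}H_x(1)\,dx .
\end{equation}
Let $\tilde E$ be the $p$-energy computed with the norm of $L^2(\Sp)$. We have $\|\partial_\theta u_0\|_{L^2}=c|\theta'|/r$, and $\avg|\theta'|^{p-2}\theta'\otimes\theta\,d\theta$ is a positive multiple of the projection onto $\hx^\perp$. Convexity therefore yields
\[
\tilde E(v,B)-\tilde E(u_0,B)\geq c\int_{\Sp}\int_Br^{1-p}\,e\cdot\nabla w_z\,dx\,dz .
\]
Since $\dv(r^{1-p}e)=-(n-2)r^{-p}\tan\lambda$, the right-hand side equals
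\[
-c\int_Br^{-p}\int_{-\pi/2}^{\pi/2}\tan\lambda\;H_x(\tan\lambda)\cos^{n-2}\lambda\,d\lambda\,dx .
\]
By Lemma \ref{lem:concave}, $|H_x(t)|\le H_x(1)\max\{1,|t|\}$. As $n\geq4$, the last expression is at least $-C\int_Br^{-p}H_x(1)\,dx$.

Now equip $C(\Sp)$ with the equivalent strictly convex norm
\[
\big(\|f\|_\infty^p+\ep\|f\|_{L^2}^p\big)^{1/p}.
\]
Its energy is $E+\ep\tilde E$, for which \eqref{eq:strict} still holds, with a smaller $c$, if $\ep=\ep(n,p)$ is small. So $u_0$ remains the unique minimizer.

To prove (ii), let $(a_j)_{j\geq1}$ be dense in $\R^n$. In the $\ell^p$-sum of countably many copies of $C(\Sp)$, with either of the two norms, set
\[
X_1=\prod_j2^{-j}X_0,\qquad u_1(x)=\big(2^{-j}u_0(x-a_j)\big)_j .
\]
The set $X_1$ is compact and convex, and an $\ell^p$-sum of strictly convex spaces is strictly convex. The energy of a mapping into $X_1$ is the sum of the energies of its components. This is clear for finitely many components, and follows in general by truncation and lower semicontinuity. Hence $u_1$ has locally finite energy and is the unique minimizer on each ball. Its essential oscillation in every neighborhood of $a_j$ is at least $2^{-j}\pi$.
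\end{proof}

\section{Proof of Theorem \ref{thm:dimension}}\label{sec:dimension}

We adapt the dimension reduction of Federer and Almgren; see \cite{Si}. Blow-ups of $u$ need not converge, so we pass to the limit only in their energy measures.

Let $u$ be minimizing and put $\Theta(a,r)=r^{p-n}E(u,B_r(a))$.

\begin{lemma}[Monotonicity]\label{lem:monotone}
The function $\Theta(a,\cdot)$ is non-decreasing, and so has a limit $\Theta(a)$ at $0$. For each $\ep>0$ there is $C_\ep=C(n,p,\ep)$ such that
\[
r^{-n}\int_{B_r(a)}F_u(x,x-a)^p\,dx\le\ep\,\Theta(a,r)+C_\ep\big(\Theta(a,r)-\Theta(a)\big).
\]
\end{lemma}

\begin{proof}
Let $a=0$. For a seminorm $F$, set $D(F)=\avg(F(\theta)^p-F(\theta')^p)\,d\theta$, where $\theta'$ is the projection to $\hx^\perp$. Comparing $u$ with the homogeneous extension of its trace, as in \eqref{eq:decay}, we get
\[
\partial_r\Theta(0,r)\geq r^{p-n}\int_{\partial B_r}D(F_u)\geq0 .
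\]
If $F(\hx)>0$, the convexity inequality behind \eqref{eq:projection} is strict for $\theta$ near $\hx$, and so $D(F)>0$. The seminorms with $\avg F^p=1$ form a compact set. Therefore
\[
F(\hx)^p\le\ep\avg F^p+C_\ep D(F)
\]
for every seminorm $F$. Integration over $B_r$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dimension}]
Set $m=\lceil n_p\rceil-1$ and $k=n-m\geq1$. Then $m\geq3$ and $p<m<n_p$. Suppose that $\mathcal H^t(S_u)>0$ for some $t>k-1$. There are $\Theta_0>0$ and $A\subset\subset\Omega$ with $\mathcal H^t(A)>0$ and $\Theta\geq\Theta_0$ on $A$. For each $i$ choose $r_i<1/i$ so that
\[
A_i=\{a\in A:\ \Theta(a,r_i)-\Theta(a)\le1/i\}
\]
has positive $\mathcal H^t$ measure.

There is $\gamma=\gamma(n,k,t)>0$ with the following property. For each $i$ there are $a_i\in A_i$ and $\varrho_i<r_i/i$ such that $A_i\cap B_{\varrho_i}(a_i)$ is not within distance $\gamma\varrho_i$ of any $(k-1)$-plane through $a_i$. Otherwise, the part of $A_i$ in every small ball of radius $\varrho$ centered on $A_i$ could be covered by $C\gamma^{1-k}$ such balls of radius $4\gamma\varrho$. For small $\gamma$, iteration would give $\mathcal H^t(A_i)=0$.

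Let $v_i(x)=u(a_i+\varrho_ix)$. By monotonicity,
\begin{equation}\label{eq:bounds}
E(v_i,B_1)\geq\Theta_0,\qquad E(v_i,B_R(x))\le CR^{n-p}
\end{equation}
for all balls in a given bounded set and all large $i$. Passing to a subsequence, we find points $b_0^i=0,b_1^i,\dots,b_k^i$ of $\varrho_i^{-1}(A_i-a_i)$ which converge to affinely independent points. After a rotation, the limits span $\{0\}\times\R^k$.

By Lemma \ref{lem:monotone}, $F_{v_i}(x,x-b_j^i)\to0$ in $L^p_{\rm loc}$ for each $j$. By the triangle inequality and \eqref{eq:bounds}, the same is true of $F_{v_i}(x,x)$ and of $F_{v_i}(x,b)$ for each $b\in\{0\}\times\R^k$. In the notation of Section \ref{sec:regular}, this means that
\begin{equation}\label{eq:normal}
N_{v_i}\to0\quad\text{in }L^p_{\rm loc}(\{r>0\}).
\end{equation}

Put $\lambda_i=r^p\Lambda_{v_i}$. By \eqref{eq:split} and \eqref{eq:normal}, for each set $U$ considered there,
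\begin{equation}\label{eq:reduced}
E(v_i,U)=c\int_U\lambda_i\,r^{m-1-p}\,dr\,dx''+o(1),
\end{equation}
where on the right $U$ is viewed as a subset of $\Hs$. We may assume that the measures $\lambda_i\,dr\,dx''$ converge weakly to a Radon measure $\lambda$ on $\Hs$. By \eqref{eq:bounds} and a covering, the energy of $v_i$ in $B_1\cap\{r<R\}$ is at most $CR^{m-p}$. Hence $\lambda\neq0$.

We claim that $\lambda$ is a constant multiple of Lebesgue measure. Let $\Phi_h$ be the flow of a compactly supported smooth vector field $\xi$ on $\Hs$, lifted to $\R^n$ by keeping $\hx$ fixed. The competitors $v_i\circ\Phi_h^{-1}$ satisfy \eqref{eq:normal}, and they satisfy \eqref{eq:reduced} with $\lambda_i\circ\Phi_h^{-1}$ in place of $\lambda_i$. Minimality and a change of variables in $\Hs$ give
\[
\int_{\Hs}\Big((r\circ\Phi_h)^{m-1-p}\det D\Phi_h-r^{m-1-p}\Big)\,d\lambda\geq0
\]
for all $h\in\R$. Differentiating at $h=0$, we get $\int\dv(r^{m-1-p}\xi)\,d\lambda=0$ for every $\xi$. This proves the claim.

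Finally, apply Lemma \ref{lem:average} to $v_i$, with $\eta$ and $\ep$ from Lemma \ref{lem:hardy}. The resulting competitors $\tilde v_i$ satisfy
\[
\limsup_{i\to\infty}\big(E(\tilde v_i,U)-E(v_i,U)\big)\le c\int_{\Hs}W_\ep\,r^{m-1-p}\,d\lambda<0 .
\]
This contradicts minimality. Hence $\dim_{\mathcal H}S_u\le k-1=n-\lceil n_p\rceil$.

Equality holds for the mapping $u_0$ of Theorem \ref{thm:singular} in dimension $\lceil n_p\rceil$, regarded as a function of $n$ variables.
\end{proof}

\section{Proof of Theorem \ref{thm:smooth}}\label{sec:smooth}

\subsection{H\"older continuity in all dimensions}

\begin{proof}[Proof of Theorem \ref{thm:smooth}(i)]
By adding variables we may assume that $n>p$. It suffices to prove \eqref{eq:extension} with $\delta=\delta(n,p,\varpi)$, since the proof of Theorem \ref{thm:regular} then applies.

The smoothness assumption implies that, as $t\to0$,
\begin{equation}\label{eq:smooth}
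\tfrac12\big(F(a+b)^p+F(a-b)^p\big)\le F(a)^p+o(t)\big(F(a)^p+t^{-p}F(b)^p\big),
\end{equation}
where $o(t)$ depends only on $p$ and $\varpi$. To see this, normalize the last bracket to be $1$ and fix $\ep>0$. The numbers $F(a\pm b)-F(a)$ have modulus at most $t$. If $F(a)\le\ep$, the left-hand side exceeds $F(a)^p$ by at most $p(\ep+t)^{p-1}t$. If $F(a)>\ep$, the sum of those two numbers is at most $\varpi(t/\ep)$, and Taylor's formula bounds the excess by $p\,\varpi(t/\ep)+C_\ep t^2$. As $\ep$ is arbitrary, \eqref{eq:smooth} follows.

Given $\varphi$, use Poincar\'e's inequality on the sphere to choose $P\in X$ with $\int d(\varphi,P)^p\le CE(\bar\varphi,B_1)$. Let
\[
v(r\hx)=\sigma\big(\varphi(\hx),P,t(1-r)\big).
\]
Then $F_v(\theta')\le(1-t(1-r))F_{\bar\varphi}(\theta')$ and $F_v(\hx)\le t\,d(\varphi,P)$. We apply \eqref{eq:smooth} with $a=\theta'$ and $b=\theta_1\hx$, and integrate. Since $e_{\bar\varphi}$ is homogeneous of degree $-p$,
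\[
E(v,B_1)\le\Big(1-\frac t{n-p+1}+o(t)\Big)E(\bar\varphi,B_1).
\]
A small fixed $t$ gives \eqref{eq:extension}.
\end{proof}

\subsection{Flat Finsler targets}

Let $n>p$, and let $\mathcal V$ be the space of traceless symmetric $n\times n$ matrices, with a norm invariant under conjugation by $O(n)$. For $\gamma\geq0$ put
\[
w_\gamma(x)=r^\gamma\psi(\hx),\qquad\psi(\hx)=\hx\otimes\hx-\tfrac1nI .
\]
Then $\partial_\theta w_\gamma=r^{\gamma-1}A_\gamma$, where $A_\gamma=\gamma\theta_1\psi+\hx\otimes\theta'+\theta'\otimes\hx$. Up to the factor $|\Sp^{n-1}|$, the energy of $w_\gamma$ on $B_1$ is
\[
\mathcal E(\gamma)=\frac{J(\gamma)}{n-p+p\gamma},\qquad J(\gamma)=\avg\|A_\gamma\|^p\,d\theta .
\]
The function $J$ is convex and even on $\R$.

\begin{lemma}\label{lem:critical}
If the norm is smooth off the origin and $\gamma>0$ is a critical point of $\mathcal E$, then $w_\gamma$ is minimizing on $\R^n$.
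\end{lemma}

\begin{proof}
Let $\Phi=\|\cdot\|^p$ and $T=\avg\nabla\Phi(\partial_\theta w_\gamma)\otimes\theta\,d\theta$. The field $T$ is $O(n)$-equivariant and homogeneous of degree $(p-1)(\gamma-1)>1-n$. It is therefore smooth off the origin, and its distributional divergence is a locally integrable function. The matrices in $\mathcal V$ fixed by the stabilizer of $\hx$ are the multiples of $\psi(\hx)$. Hence
\[
\dv T=b\,r^{(p-1)(\gamma-1)-1}\psi(\hx)
\]
for some $b\in\R$. Testing on $B_1$ with $\partial_\gamma w_\gamma=r^\gamma\log r\,\psi$ shows that $\mathcal E'(\gamma)$ is a positive multiple of $b$. Thus $\dv T=0$, and $w_\gamma$ is minimizing because the energy is convex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}(ii)]
Consider first the operator norm. We have $\|A_0\|_{\rm op}=|\theta'|$. Testing $A_\gamma$ on the unit vectors $(\hx\pm\theta'/|\theta'|)/\sqrt2$ gives
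\[
\|A_\gamma\|_{\rm op}\geq|\theta'|+\frac{n-2}{2n}\,\gamma|\theta_1| .
\]
Hence $\mathcal E'(0+)>0$ provided that $(n-p)\frac{n-2}{2n}\,\Ex_n|s|>1$. Explicitly, this condition reads
\[
(n-p)(n-2)>2n(n+p-2)\int_0^{\pi/2}\cos^{n+p-2}t\,dt ,
\]
and it holds for all large $n$. For $p=2$ it becomes $(1-2/n)^2>2\int_0^{\pi/2}\cos^nt\,dt$. This is true for $n=13$, since $121/169>2048/3003$, and so for all $n\geq13$.

We have $\tr A_\gamma^2\geq\tr A_0^2=2|\theta'|^2$. So the inequality $\mathcal E'(0+)>0$ persists for the strictly convex norm given by
\[
\|A\|_*^2=\|A\|_{\rm op}^2+\ep\tr A^2
\]
with a small fixed $\ep>0$. By convexity of $J$, this norm satisfies $\mathcal E(\alpha)>\mathcal E(0)$ for every $\alpha>0$.

The squared norms
\[
\|A\|_j^2=(\tr A^{2j})^{1/j}+\ep\tr A^2
\]
are smooth with positive definite Hessian off the origin, and converge to $\|A\|_*^2$. Given $\alpha>0$, we thus have $\mathcal E_j(\alpha)>\mathcal E_j(0)$ for all large $j$. On the other hand, $J_j$ is even and differentiable, so $\mathcal E_j'(0)<0$. Hence $\mathcal E_j$ has a critical point $\gamma_j\in(0,\alpha)$. By Lemma \ref{lem:critical}, $w_{\gamma_j}$ is minimizing for $\|\cdot\|_j$, and it is not $C^{0,\alpha}$ near the origin.

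Since $\alpha$ is arbitrary, we may choose $\gamma_j\to0$. All the $w_\gamma$ have the same trace on $\partial B_1$. Passing to the limit in the minimizing inequality shows that $w_0$ minimizes the energy of $\|\cdot\|_*$ on $B_1$, and by scaling on every ball. The mapping $w_0$ is discontinuous at the origin.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The proof of Theorem \ref{thm:regular} uses neither an Euler--Lagrange equation nor derivatives of the metric of $M$. It therefore applies to continuous Riemannian metrics, and to $Q$-minimizers with $Q$ close to $1$ in terms of $n$ and $p$.

We leave three questions open.
\begin{enumerate}
\item The targets in Theorem \ref{thm:singular} are convex subsets of infinite-dimensional spaces. When $p=2$ and the target is a whole normed space, we have proved continuity for $n\le6$ and its failure for $n\geq13$. We have not decided the dimensions in between.
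\item At points outside $S_u$, the mean oscillation of $u$ tends to zero by Poincar\'e's inequality. For $n\geq n_p$ we do not know whether $u$ must be continuous at such points.
\item We have not determined the best exponent in Theorem \ref{thm:regular}. In particular, we do not know whether Lipschitz continuity survives in low dimensions.
\end{enumerate}

\end{document}
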